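\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\diff}{{\rm d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand\P{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\Neg}{\mathcal{N}}

\title[Entropy and Lyapunov exponents: a Dirichlet principle]{Entropy and Lyapunov exponents of symmetric random walks: a Dirichlet principle}
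\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider symmetric random walks on planar Cayley graphs of Fuchsian groups, for instance on free groups and surface groups with their standard generators. We show that the asymptotic entropy is the infimum of a Dirichlet energy, and deduce that it is a concave function of the step distribution. For surface groups we prove that the Green metric of such a walk is dual to a geodesic current, which answers a question of Mart\'inez-Granado and Thurston. We also obtain a Dirichlet principle for the Lyapunov exponent of a symmetric measure on $\SL_2(\C)$. It implies that this exponent is concave and superadditive under convolution. Both properties fail for $3\times 3$ matrices.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $\Gamma$ be a countable group and let $\mu$ be a finitely supported probability measure on $\Gamma$. The random walk $Z_n=g_1\cdots g_n$, whose steps $g_i$ are independent with law $\mu$, has distribution $\mu^{*n}$. Its \textbf{asymptotic entropy} is
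$$h(\mu):=\lim_{n\to\infty}\frac1n H(\mu^{*n})=\inf_{n\geq 1}\frac1n H(\mu^{*n}),\quad\text{where}\quad H(\mu):=-\sum_{g\in\Gamma}\mu(g)\log\mu(g).$$
We refer to \cite{KV,woess} for the general theory. On a hyperbolic group, $h$ is an analytic function of the weights of $\mu$ when the support is a fixed generating set \cite{ledrappier,gouezel}. Much less is known about the global shape of this function. The Shannon entropy $H$ is concave, but $\mu^{*n}$ is not linear in $\mu$, so concavity does not pass to the limit. The aim of this paper is to prove it for a natural class of walks by means of a variational principle.
\vskip5pt
We denote by $\check\mu$ the image of $\mu$ under $g\mapsto g^{-1}$ and say that $\mu$ is \textbf{symmetric} if $\check\mu=\mu$. For a finite generating set $S=S^{-1}$ that does not contain the identity, $\Prob(S)$ is the simplex of symmetric probability measures with support in $S$.

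By a \textbf{Fuchsian group} we always mean a finitely generated, non-elementary, discrete group of isometries of the hyperbolic plane $\HH^2$ without parabolic elements. We fix a point $o\in\HH^2$ with trivial stabilizer and identify $\Gamma$ with the orbit of $o$. Thus $o$ also stands for the identity element. The generating set $S$ is called \textbf{planar} if the edges $\{x,xs\}$ of its Cayley graph can be drawn in $\HH^2$ as arcs of bounded diameter that meet only at common endpoints. The side pairings of a Dirichlet polygon form a planar set. So do the standard generators of a free group, realized as a Schottky group, and those of the fundamental group of a closed hyperbolic surface.

A function $\psi$ on $\Gamma$ is of \textbf{negative type} if $\psi(g)=\|g\cdot x-x\|^2$ for some action of $\Gamma$ by affine isometries of a real Hilbert space and some point $x$ of that space. Let $\Neg(\Gamma)$ be the set of functions of negative type whose critical exponent is at most one, that is,
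$$\sum_{g\in\Gamma}e^{-t\psi(g)}<+\infty\quad\text{for every } t>1.$$
This set does not depend on any measure. We can now state the main theorem.

\begin{theorem}\label{thm:entropy}
Let $\Gamma$ be a Fuchsian group and let $S$ be a planar generating set. Then
\begin{equation}\label{eq:entropy}
h(\mu)=\inf_{\psi\in\Neg(\Gamma)}\ \sum_{s\in S}\mu(s)\,\psi(s)\quad\text{for every }\mu\in\Prob(S).
\end{equation}
In particular, $h$ is concave on $\Prob(S)$.
\end{theorem}

For a free group with its standard generators, Gilch and Ledrappier \cite{GL} showed that $h$ attains its maximum on $\Prob(S)$ at the uniform measure. To our knowledge, the question of concavity goes back to their paper and was open even in that case. Our proof uses planarity in an essential way, and we do not know whether $h$ is concave on $\Prob(S)$ for an arbitrary $S$.

A related question is whether the entropy increases with the jump rates. For a symmetric function $r\geq 0$ on $S$ with total mass $|r|>0$, set $h(r):=|r|\,h(r/|r|)$. This is the entropy of the continuous-time walk with rates $r$. Lyons and White \cite{LW} used reflections to prove monotonicity theorems for Coxeter systems, whose Cayley graphs include the regular trees. They showed that these theorems fail for some other Cayley graphs, and asked for which graphs and which quantities monotonicity holds.

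\begin{corollary}\label{cor:rates}
Let $\Gamma$ and $S$ be as in Theorem \ref{thm:entropy}.
\begin{enumerate}
\item We have $h(r+r')\geq h(r)+h(r')$. In particular, $h(r)$ is non-decreasing in $r$.
\item If $\Gamma$ is the fundamental group of a closed orientable surface of genus $k\geq 2$ and $S$ is its standard generating set, then the simple random walk maximizes $h$ on $\Prob(S)$.
\end{enumerate}
\end{corollary}

The functions $\psi$ that we use in \eqref{eq:entropy} come from the Green metric, introduced in \cite{BB}. When the support of $\mu$ is $S$, the Green function, the \textbf{Green metric} and its stable length are
$$\Gr(x,y):=\sum_{n\geq 0}\mu^{*n}(x^{-1}y),\qquad d_\mu(x,y):=\log\frac{\Gr(o,o)}{\Gr(x,y)},\qquad \ell_\mu(g):=\lim_{n\to\infty}\frac1n d_\mu(o,g^n).$$

On a surface group, many length functions are intersection numbers with a geodesic current in the sense of Bonahon \cite{bonahon}. Examples come from negatively curved metrics and from Hitchin representations, see \cite{otal,MZ}. Mart\'inez-Granado and Thurston have recently characterized these length functions. They ask whether $\ell_\mu$ is one of them for at least one admissible measure $\mu$ \cite[Question 11.8]{MGT}. Our second result gives a positive answer, which applies in particular to the simple random walk. The definitions are recalled in Section \ref{sec:currents}.

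\begin{theorem}\label{thm:current}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface. Let $\mu$ be a symmetric probability measure whose support is a planar generating set. Then there is a geodesic current $\lambda_\mu$ without atoms such that
$$\ell_\mu(g)=i(\lambda_\mu,g)\quad\text{for every } g\in\Gamma\setminus\{o\}.$$
\end{theorem}

The last part of the paper deals with random matrices. If $\mu$ is a probability measure on $\SL_m(\C)$ with a finite first moment, i.e.\ $\int\log\|g\|\,\diff\mu(g)<+\infty$, its \textbf{Lyapunov exponent} is $\gamma(\mu):=\lim\frac1n\E\log\|g_n\cdots g_1\|$. For $g\in\SL_2(\C)$ and for a real function $\varphi$ on $\P^1=\C\cup\{\infty\}$, set
$$\theta_g([v]):=\log\frac{\|gv\|}{\|v\|}\qquad\text{and}\qquad D(\varphi):=\frac1{2\pi}\int_\C|\nabla\varphi|^2\,\diff x\,\diff y.$$

\begin{theorem}\label{thm:lyapunov}
Let $\mu$ and $\eta$ be symmetric probability measures on $\SL_2(\C)$ with finite first moments. Then
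\begin{equation}\label{eq:lyapunov}
\gamma(\mu)=\frac12\inf_{\varphi\in\mathcal C^\infty(\P^1)}\int D(\theta_g+\varphi\circ g-\varphi)\,\diff\mu(g).
\end{equation}
Moreover, for $0\leq\varepsilon\leq 1$ we have
\begin{equation}\label{eq:lyap-ineq}
\gamma\big((1-\varepsilon)\mu+\varepsilon\eta\big)\geq(1-\varepsilon)\gamma(\mu)+\varepsilon\gamma(\eta)\qquad\text{and}\qquad\gamma(\eta*\mu)\geq\gamma(\mu)+\gamma(\eta).
\end{equation}
Each of these two inequalities fails on $\SL_m(\R)$ for every $m\geq 3$.
\end{theorem}

No irreducibility is assumed here. Earlier work on the dependence of $\gamma$ on the weights, such as the analyticity theorem of Peres \cite{peres}, is mostly of a local nature. We will also get a sharp lower bound for products of independent matrices with different laws, see Proposition \ref{prop:nonstationary}.

\section{Affine actions and the Dirichlet principle}\label{sec:dirichlet}

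We begin with two facts on random affine isometries. The first one identifies a rate of escape with a minimal energy and is behind both \eqref{eq:entropy} and \eqref{eq:lyapunov}.

Let $G$ be a countable group or $\SL_2(\C)$, acting continuously by affine isometries on a separable real Hilbert space $\Hil$. Write $g\cdot x=\pi(g)x+b(g)$, where $\pi$ is an orthogonal representation. Then
\begin{equation}\label{eq:cocycle}
b(gg')=b(g)+\pi(g)b(g')\qquad\text{and}\qquad\pi(g^{-1})b(g)=-b(g^{-1}).
\end{equation}
Set $\psi(g):=\|b(g)\|^2$. In this section all measures are assumed to satisfy $\int\psi\,\diff\mu<+\infty$. This condition is preserved by $\mu\mapsto\check\mu$ and by convolution. Define the \textbf{energy} of $\mu$ by
$$\En(\mu):=\inf_{x\in\Hil}\int_G\|g\cdot x-x\|^2\,\diff\mu(g).$$

The next proposition is a form of the classical variational formula for the diffusivity of a reversible process \cite{kipnis-varadhan}. Closely related statements for cocycles appear in \cite{naor-peres,erschler-ozawa}. We give the proof because we need the exact constant and have no spectral gap at our disposal.

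\begin{proposition}\label{prop:dirichlet}
If $\mu$ is a symmetric probability measure on $G$, then
$$\lim_{n\to\infty}\frac1n\E\,\psi(Z_n)=\En(\mu).$$
\end{proposition}

\begin{proof}
Set $\Psi:=\int\psi\,\diff\mu$, $v:=\int b\,\diff\mu$ and $P:=\int\pi\,\diff\mu$. As $\mu$ is symmetric, $P$ is a self-adjoint contraction. Let $\sigma$ be the spectral measure of $P$ at the vector $v$, a finite measure on $[-1,1]$. Expanding the square and using \eqref{eq:cocycle} we get
$$E(x):=\int_G\|g\cdot x-x\|^2\,\diff\mu(g)=\Psi-4\langle v,x\rangle+2\langle(1-P)x,x\rangle.$$

\noindent\textbf{Claim:} The integral $I:=\int(1-t)^{-1}\diff\sigma(t)$ is finite and $\En(\mu)=\Psi-2I$.
\vskip5pt
Indeed, for $\varepsilon>0$ and $x_\varepsilon:=(1+\varepsilon-P)^{-1}v$ we have
$$0\leq\En(\mu)\leq E(x_\varepsilon)\leq\Psi-2\int\frac{\diff\sigma(t)}{1+\varepsilon-t}.$$
Letting $\varepsilon\to0$ shows that $\sigma\{1\}=0$, that $I$ is finite and that $\En(\mu)\leq\Psi-2I$. Conversely, $\langle v,x\rangle^2\leq I\,\langle(1-P)x,x\rangle$ by the Cauchy--Schwarz inequality. Hence $E(x)\geq\Psi-2I$ for every $x$, and the claim follows.
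\vskip5pt
By \eqref{eq:cocycle} we have $b(Z_n)=\sum_{j=1}^n\pi(Z_{j-1})b(g_j)$. For $j<k$, the scalar product of the terms of index $j$ and $k$ is
$$-\big\langle b(g_j^{-1}),\,\pi(g_{j+1}\cdots g_{k-1})b(g_k)\big\rangle.$$
By independence and symmetry, its expectation is $-\langle v,P^{k-j-1}v\rangle$. Therefore
$$\E\,\psi(Z_n)=n\Psi-2\int\sum_{m=0}^{n-2}(n-1-m)t^m\,\diff\sigma(t)=n\,\En(\mu)+2\int\frac{1-t^n}{(1-t)^2}\,\diff\sigma(t).$$
On $[-1,1)$ the function $\frac{1-t^n}{n(1-t)}$ takes values in $[0,1]$ and tends to zero pointwise. Since $I$ is finite, the last integral is $o(n)$ by dominated convergence.
\end{proof}

The second fact requires neither symmetry nor stationarity. It will be used only in Section \ref{sec:lyapunov}.

\begin{proposition}\label{prop:martingale}
Let $g_1,\ldots,g_n$ be independent elements of $G$ with laws $\mu_1,\ldots,\mu_n$. Then
$$\E\,\psi(g_1\cdots g_n)\geq\frac12\sum_{k=1}^n\En(\check\mu_k*\mu_k).$$
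\end{proposition}

\begin{proof}
Set $y_k:=\E\,[g_{k+1}\cdots g_n\cdot0]$, with $y_n:=0$. Affine maps commute with expectations, so $y_{k-1}=\E\,[g_k\cdot y_k]$ and $M_k:=g_1\cdots g_k\cdot y_k$ is a martingale. Its last term is $b(g_1\cdots g_n)$. If $g_k'$ is an independent copy of $g_k$, then
$$\E\|M_k-M_{k-1}\|^2=\E\|g_k\cdot y_k-y_{k-1}\|^2=\frac12\E\|g_k\cdot y_k-g_k'\cdot y_k\|^2=\frac12\E\|(g_k')^{-1}g_k\cdot y_k-y_k\|^2.$$
This is at least $\frac12\En(\check\mu_k*\mu_k)$. The result follows from the orthogonality of the increments.
\end{proof}

\section{Planarity and the Green metric}\label{sec:green}

In this section $\Gamma$ is a Fuchsian group and $\mu$ is a symmetric probability measure whose support is a planar generating set $S$. We will show that $d:=d_\mu$ differs by a bounded amount from a distance of negative type.

Let $\Lambda\subset\partial\HH^2$ be the limit set of $\Gamma$. The group $\Gamma$ is word hyperbolic and the compact subset $\overline\Gamma:=\Gamma\cup\Lambda$ of the closed disc is its Gromov compactification. Since $\Gamma$ is not amenable, Kesten's theorem gives a constant $\rho<1$ such that $\mu^{*n}(g)\leq\rho^n$ for all $n$ and $g$. Denoting by $|g|$ the word length, we obtain
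\begin{equation}\label{eq:green-decay}
\Gr(o,g)\leq\frac{\rho^{|g|}}{1-\rho}.
\end{equation}
The function $\Gr$ is symmetric, and $d$ is a left-invariant distance on $\Gamma$. Consider the Gromov product
$$(x|y):=\frac12\big(d(o,x)+d(o,y)-d(x,y)\big).$$

We will use the following consequence of Ancona's inequalities \cite{ancona}. It holds for any finitely supported symmetric measure that generates a non-elementary hyperbolic group, see \cite[Cor.~1.2]{BHM11} and \cite[Thms.~4.2 and 6.1]{NS}.

\begin{theorem}[Blach\`ere--Ha\"issinsky--Mathieu, Nica--\v Spakula]\label{thm:gromov-product}
The Gromov product of the Green metric extends to a continuous function from $\overline\Gamma\times\overline\Gamma$ to $[0,+\infty]$. It is infinite exactly at the points $(\xi,\xi)$ with $\xi\in\Lambda$.
\end{theorem}

For $x,y\in\Gamma$, define a continuous function on $\overline\Gamma$ by
\begin{equation}\label{eq:def-f}
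f_{x,y}(z):=2(x|z)-2(y|z)-d(o,x)+d(o,y).
\end{equation}
When $z\in\Gamma$ we have
$$f_{x,y}(z)=d(y,z)-d(x,z)=\log\frac{\Gr(x,z)}{\Gr(y,z)}.$$
By continuity, the following relations hold on all of $\overline\Gamma$:
\begin{equation}\label{eq:f-properties}
|f_{x,y}|\leq d(x,y),\qquad f_{x,y}=f_{x,o}-f_{y,o},\qquad f_{gx,gy}(gz)=f_{x,y}(z).
\end{equation}

\begin{lemma}\label{lemma:connected}
Let $x\neq y$ and $t\in\R$. Each of the sets $U^+:=\{z\in\Gamma:f_{x,y}(z)>t\}$ and $U^-:=\{z\in\Gamma:f_{x,y}(z)<t\}$ is either empty or connected in the Cayley graph.
\end{lemma}

\begin{proof}
Set $w(z):=\Gr(z,x)-e^t\,\Gr(z,y)$, so that $U^+=\{w>0\}$ and $U^-=\{w<0\}$. By \eqref{eq:green-decay}, $w$ tends to zero at infinity. It also satisfies
$$w(z)-\sum_{s\in S}\mu(s)w(zs)=\mathbf 1_{\{z=x\}}-e^t\,\mathbf 1_{\{z=y\}}.$$

Suppose that a component $U$ of $U^+$ does not contain $x$. The function $w$ attains its maximum $M>0$ over $U$ at some point $z$. A neighbour of $z$ either belongs to $U$ or satisfies $w\leq0$. Since $M\leq\sum\mu(s)w(zs)$, all neighbours of $z$ belong to $U$ and $w$ equals $M$ at each of them. Repeating this gives $w\equiv M$ on $\Gamma$, which is impossible. So every component of $U^+$ contains $x$. The same argument for $-w$ shows that every component of $U^-$ contains $y$.
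\end{proof}

The next proposition is the only place where planarity enters. It says that $f_{x,y}$ goes up once and down once along the circle.

\begin{proposition}\label{prop:unimodal}
Let $x,y\in\Gamma$ and $f:=f_{x,y}$. There are no four distinct points $\xi_1,\xi_2,\xi_3,\xi_4$ of $\Lambda$, in cyclic order, such that
$$\min\big(f(\xi_1),f(\xi_3)\big)>\max\big(f(\xi_2),f(\xi_4)\big).$$
\end{proposition}

\begin{proof}
Suppose that such points exist. Then $x\neq y$. Choose $t$ strictly between the two sides of the inequality, and let $U^\pm$ be as in Lemma \ref{lemma:connected}. For each $j$, take a geodesic ray of the Cayley graph converging to $\xi_j$. As $f$ is continuous on $\overline\Gamma$, a tail of this ray lies in $U^+$ for $j=1,3$ and in $U^-$ for $j=2,4$.

By Lemma \ref{lemma:connected} we can join these tails. We get a bi-infinite path in $U^+$ from $\xi_1$ to $\xi_3$ and a bi-infinite path in $U^-$ from $\xi_2$ to $\xi_4$. Draw the two paths in $\HH^2$ and add their endpoints. Since the edges have bounded hyperbolic diameter, the results are continuous curves in the closed disc. The paths have no common vertex, so the curves are disjoint. But two curves in the closed disc that join linked pairs of boundary points must meet. This is a contradiction.
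\end{proof}

\begin{remark}\rm
Proposition \ref{prop:unimodal} is an infinite-volume counterpart of the positivity of $2\times 2$ minors for finite networks drawn in a disc, see Curtis--Ingerman--Morrow \cite{CIM} and Fomin \cite{fomin}.
\end{remark}

Define now
$$\psi_\mu(g):=\frac12\Big(\max_\Lambda f_{g,o}-\min_\Lambda f_{g,o}\Big).$$

\begin{proposition}\label{prop:negative-type}
The function $\psi_\mu$ belongs to $\Neg(\Gamma)$. Moreover, there is a constant $C>0$ such that
\begin{equation}\label{eq:comparison}
d(o,g)-C\leq\psi_\mu(g)\leq d(o,g)\quad\text{for every } g\in\Gamma.
\end{equation}
\end{proposition}

\begin{proof}
For a closed subset $A$ of $\Lambda$, set $\delta_A(x,y):=\frac12(\max_Af_{x,y}-\min_Af_{x,y})$. By \eqref{eq:f-properties}, the kernel $\delta_\Lambda$ is symmetric and left-invariant, and $\delta_\Lambda(x,y)=\psi_\mu(x^{-1}y)$.
\vskip5pt
\noindent\textbf{Claim 1.} The function $\psi_\mu$ is of negative type.
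\vskip5pt
By Schoenberg's criterion \cite[Section 2.10 and Appendix C]{BHV}, it is enough to check that
\begin{equation}\label{eq:schoenberg}
\sum_{j,k}c_jc_k\,\delta_\Lambda(x_j,x_k)\leq0
\end{equation}
for every finite family of points $x_j\in\Gamma$ and real numbers $c_j$ with $\sum c_j=0$.

Let $A=\{\xi_1,\ldots,\xi_m\}$ be a finite subset of $\Lambda$ in cyclic order, and set $\xi_{m+1}:=\xi_1$. Let $f:=f_{x,y}$. For $t\notin f(A)$, denote by $N(t)$ the number of indices $l$ such that $t$ lies between $f(\xi_l)$ and $f(\xi_{l+1})$. This number is even, and Proposition \ref{prop:unimodal} shows that it is less than $4$. So it equals $2$ between $\min_Af$ and $\max_Af$, and $0$ elsewhere. Integrating in $t$ gives
$$\delta_A(x,y)=\frac14\sum_{l=1}^m|f(\xi_{l+1})-f(\xi_l)|=\frac14\sum_{l=1}^m|\Phi_l(x)-\Phi_l(y)|,$$
where $\Phi_l(x):=f_{x,o}(\xi_{l+1})-f_{x,o}(\xi_l)$. For real numbers $u_j$ we have
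$$\sum_{j,k}c_jc_k|u_j-u_k|=-2\int_\R\Big(\sum_jc_j\mathbf 1_{\{t<u_j\}}\Big)^2\diff t\leq0.$$
Hence \eqref{eq:schoenberg} holds with $\delta_A$ in place of $\delta_\Lambda$. Letting $A$ increase to a dense subset of $\Lambda$ proves the claim.
\vskip5pt
\noindent\textbf{Claim 2.} The estimate \eqref{eq:comparison} holds.
\vskip5pt
The upper bound follows from \eqref{eq:f-properties}. Fix two distinct points $\xi,\xi'$ of $\Lambda$. By Theorem \ref{thm:gromov-product}, the function $z\mapsto\min((z|\xi),(z|\xi'))$ is finite and continuous on $\overline\Gamma$, so it is bounded by a constant $C_0$. From \eqref{eq:def-f} we get $\min_\Lambda f_{g,o}\leq2C_0-d(o,g)$. Applying this to $g^{-1}$ and using \eqref{eq:f-properties} gives
$$\max_\Lambda f_{g,o}=-\min_\Lambda f_{g^{-1},o}\geq d(o,g)-2C_0.$$
So the lower bound holds with $C=2C_0$.
\vskip5pt
It remains to bound the critical exponent. There are at most $|S|^n$ elements of length $n$. Hence
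$$\sum_{|g|=n}\Gr(o,g)\leq\sum_{k\geq0}\min\big(1,|S|^n\rho^k\big)\lesssim n+1.$$
For $t>1$, this estimate together with \eqref{eq:green-decay} and \eqref{eq:comparison} yields
$$\sum_{g\in\Gamma}e^{-t\psi_\mu(g)}\lesssim\sum_{g\in\Gamma}\Gr(o,g)^t\lesssim\sum_{n\geq0}(n+1)\rho^{(t-1)n}<+\infty.$$
Therefore $\psi_\mu\in\Neg(\Gamma)$.
\end{proof}

\section{Concavity of the entropy}\label{sec:entropy}

We now combine the two previous sections. The upper bound for $h$ below is a version of Guivarc'h's inequality between entropy, drift and growth. The lower bound is the easy half of the identity between the entropy and the drift in the Green metric \cite{BP,BHM08}.

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Denote by $R(\mu)$ the right-hand side of \eqref{eq:entropy}. It is an infimum of linear functions of $\mu$, so it is concave. We have to show that $h=R$ on $\Prob(S)$.

Let $\mu\in\Prob(S)$ and $\psi\in\Neg(\Gamma)$. Choose an affine action with $\psi(g)=\|g\cdot0\|^2$. For $t>1$, Jensen's inequality gives
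$$H(\mu^{*n})-t\,\E\,\psi(Z_n)=\E\log\frac{e^{-t\psi(Z_n)}}{\mu^{*n}(Z_n)}\leq\log\sum_{g\in\Gamma}e^{-t\psi(g)}<+\infty.$$
Divide by $n$, apply Proposition \ref{prop:dirichlet} and let $t\to1$. We get $h(\mu)\leq\En(\mu)\leq\sum\mu(s)\psi(s)$. Hence $h(\mu)\leq R(\mu)$.
\vskip5pt
For the reverse inequality, assume first that the support of $\mu$ is all of $S$. By Proposition \ref{prop:negative-type}, there is an affine action on a Hilbert space $\Hil$ with $\psi_\mu(g)=\|g\cdot0\|^2$. For $x\in\Hil$, set $\psi^x(g):=\|g\cdot x-x\|^2$. We have $\sqrt{\psi^x}\geq\sqrt{\psi_\mu}-2\|x\|$. So for each $\varepsilon>0$ the function $\psi^x-(1-\varepsilon)\psi_\mu$ is bounded from below, and $\psi^x$ also belongs to $\Neg(\Gamma)$. Taking the infimum over $x$ and using Proposition \ref{prop:dirichlet} gives
$$R(\mu)\leq\En(\mu)=\lim_{n\to\infty}\frac1n\E\,\psi_\mu(Z_n).$$
On the other hand, $\Gr(o,g)\geq\mu^{*n}(g)$. Therefore, by \eqref{eq:comparison},
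$$\E\,\psi_\mu(Z_n)\leq\E\,d_\mu(o,Z_n)\leq\log\Gr(o,o)+H(\mu^{*n}).$$
It follows that $R(\mu)\leq h(\mu)$.

Finally, let $\mu\in\Prob(S)$ be arbitrary. Set $\mu_\varepsilon:=(1-\varepsilon)\mu+\varepsilon\mu_0$, where $\mu_0$ is the uniform measure on $S$. Functions of negative type are non-negative, so $(1-\varepsilon)R(\mu)\leq R(\mu_\varepsilon)=h(\mu_\varepsilon)$. The function $h$ is upper semicontinuous on $\Prob(S)$, being the infimum of the continuous functions $\frac1nH(\mu^{*n})$. Letting $\varepsilon\to0$ gives $R(\mu)\leq h(\mu)$ in this case too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rates}]
By \eqref{eq:entropy} we have $h(r)=\inf_\psi\sum r(s)\psi(s)$, which gives (1).

For (2), write $\Gamma=\langle a_1,b_1,\ldots,a_k,b_k\mid[a_1,b_1]\cdots[a_k,b_k]\rangle$. With indices taken modulo $k$, the substitutions $(a_j,b_j)\mapsto(a_{j+1},b_{j+1})$ and $(a_j,b_j)\mapsto(b_{k+1-j},a_{k+1-j})$ send the relator to a conjugate and to its inverse, respectively. So they define automorphisms of $\Gamma$. These generate a finite group that preserves $h$ and acts transitively on the pairs $\{s,s^{-1}\}$. The average of any $\mu\in\Prob(S)$ under this group is the uniform measure $\mu_0$. By concavity, $h(\mu_0)\geq h(\mu)$.
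\end{proof}

\begin{remark}\rm
Gilch and Ledrappier also study the drift $\lim\frac1n\E|Z_n|$ on a free group. There the situation is simpler, because the standard word length is itself of negative type \cite{haagerup}. Proposition \ref{prop:dirichlet} then shows directly that the drift is concave on the set of all symmetric measures with a finite first moment.
\end{remark}

\section{Geodesic currents}\label{sec:currents}

Here we prove Theorem \ref{thm:current}. The group $\Gamma$ is now the fundamental group of a closed orientable hyperbolic surface, so $\Lambda$ is the whole circle and $\Gamma$ preserves its orientation. We keep the notation of Section \ref{sec:green} and write $[\xi,\xi']$ for the closed counterclockwise arc from $\xi$ to $\xi'$.

A geodesic of $\HH^2$ is identified with an unordered pair of distinct points of $\Lambda$. A \textbf{geodesic current} is a $\Gamma$-invariant positive Radon measure $\lambda$ on the space of geodesics. An element $g\neq o$ has an attracting fixed point $g^+$ and a repelling fixed point $g^-$. The \textbf{intersection number} $i(\lambda,g)$ is the mass of a fundamental domain for the action of $\langle g\rangle$ on the geodesics that cross the axis of $g$ transversally. Explicitly, for any $\xi$ in the open arc $(g^-,g^+)$,
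\begin{equation}\label{eq:intersection}
i(\lambda,g)=\lambda\big((g^+,g^-)\times[\xi,g\xi)\big).
\end{equation}

For four distinct points of $\Lambda$, consider the cross-ratio
$$B(\xi_1,\xi_2,\xi_3,\xi_4):=(\xi_1|\xi_4)+(\xi_2|\xi_3)-(\xi_1|\xi_3)-(\xi_2|\xi_4).$$
The passage from a positive cross-ratio to a current is standard, see \cite{otal,MZ}. The point is therefore the following lemma.

\begin{lemma}\label{lemma:positive}
If $\xi_1,\xi_2,\xi_3,\xi_4$ are in cyclic order, then $B(\xi_1,\xi_2,\xi_3,\xi_4)\geq0$.
\end{lemma}

\begin{proof}
For $x,y\in\Gamma$, set $u(\xi):=(x|\xi)-(y|\xi)$. By \eqref{eq:def-f}, the function $u-\frac12f_{x,y}$ is constant. Let $x\to\xi_1$ and $y\to\xi_2$. By Theorem \ref{thm:gromov-product}, $u(\xi_1)\to+\infty$ and $u(\xi_2)\to-\infty$. The values $u(\xi_3)$ and $u(\xi_4)$ have finite limits, and
$$u(\xi_4)-u(\xi_3)\longrightarrow B(\xi_1,\xi_2,\xi_3,\xi_4).$$
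If this limit were negative, we would eventually have $u(\xi_1)>u(\xi_3)>u(\xi_4)>u(\xi_2)$. This contradicts Proposition \ref{prop:unimodal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:current}]
Let $I$ and $J$ be disjoint closed arcs. The function $(\xi,\xi')\mapsto-(\xi|\xi')$ is continuous on $I\times J$. Its increment over a rectangle $[\xi_1,\xi_2]\times[\xi_3,\xi_4]$ is $B(\xi_1,\xi_2,\xi_3,\xi_4)$, which is non-negative by Lemma \ref{lemma:positive}. So it defines a unique Lebesgue--Stieltjes measure on $I\times J$, and this measure has no mass on horizontal or vertical segments. By uniqueness, these measures agree on overlaps and are compatible with the exchange of the two factors. We obtain a Radon measure $\lambda_\mu$ without atoms on the space of geodesics such that
\begin{equation}\label{eq:box}
\lambda_\mu\big([\xi_1,\xi_2]\times[\xi_3,\xi_4]\big)=B(\xi_1,\xi_2,\xi_3,\xi_4).
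\end{equation}

For $g\in\Gamma$, consider the continuous function $\sigma_g:=-f_{g^{-1},o}$ on $\overline\Gamma$. For $x\in\Gamma$ we have $\sigma_g(x)=d(o,gx)-d(o,x)$. Hence
\begin{equation}\label{eq:transformation}
(gx|gy)=(x|y)+\frac12\big(\sigma_g(x)+\sigma_g(y)\big).
\end{equation}
This holds on $\Gamma\times\Gamma$, and on $\overline\Gamma\times\overline\Gamma$ by continuity. The terms in $\sigma_g$ cancel in the expression of $B$. So $B$ is $\Gamma$-invariant and $\lambda_\mu$ is a geodesic current.

We now compute the intersection numbers. Let $g\neq o$. Since $g^n\to g^+$, the differences $\sigma_g(g^n)=d(o,g^{n+1})-d(o,g^n)$ converge to $\sigma_g(g^+)$. Their Ces\`aro means converge to $\ell_\mu(g)$, so $\sigma_g(g^+)=\ell_\mu(g)$. In the same way, $\sigma_g(g^{-n})=d(o,g^{n-1})-d(o,g^n)$ gives $\sigma_g(g^-)=-\ell_\mu(g)$.

For $\xi\in(g^-,g^+)$, the points $g^+,g^-,\xi,g\xi$ are in counterclockwise order. The sides of the corresponding rectangle have no mass. As $g$ fixes $g^\pm$, it follows from \eqref{eq:intersection}, \eqref{eq:box} and \eqref{eq:transformation} that
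\begin{align*}
i(\lambda_\mu,g)&=\big[(g^+|g\xi)-(g^+|\xi)\big]-\big[(g^-|g\xi)-(g^-|\xi)\big]\\
&=\frac12\big(\sigma_g(g^+)+\sigma_g(\xi)\big)-\frac12\big(\sigma_g(g^-)+\sigma_g(\xi)\big)=\ell_\mu(g).
\end{align*}
This is the required identity.
\end{proof}

\begin{remark}\rm
The current $\lambda_\mu$ should not be confused with the Na\"im current, used for instance in \cite{KT}. The latter exists without any planarity assumption and is defined by the density $e^{2(\xi|\xi')}$ with respect to the square of the harmonic measure.
\end{remark}

\section{Lyapunov exponents}\label{sec:lyapunov}

We turn to Theorem \ref{thm:lyapunov}. Let $\Hil$ be the real Sobolev space $W^{1,2}(\P^1)$ modulo constants, with the norm $\sqrt D$. The energy $D$ is invariant under M\"obius transformations, and $\theta_{gg'}=\theta_g\circ g'+\theta_{g'}$. Hence
$$g\cdot\varphi:=\varphi\circ g^{-1}+\theta_{g^{-1}}$$
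defines a continuous action of $\SL_2(\C)$ on $\Hil$ by affine isometries. Lemma \ref{lemma:energy} in the appendix shows that $\psi(g):=\|g\cdot0\|^2=D(\theta_{g^{-1}})$ satisfies
\begin{equation}\label{eq:psi-norm}
2\log\|g\|-1\leq\psi(g)\leq2\log\|g\|.
\end{equation}

\begin{remark}\rm
The existence of an affine action with such a growth goes back to Faraut and Harzallah \cite{FH}. The space $W^{1,2}(\P^1)$ was used for random matrix products by Dinh, Kaufmann and Wu \cite{DKW}, who proved a spectral gap on it and bounded $D(\theta_g)$ from above. We work with the same space and the same functions $\theta_g$. We need the two-sided estimate \eqref{eq:psi-norm}, but not the spectral gap.
\end{remark}

Let $\mu$ be symmetric with a finite first moment. By \eqref{eq:psi-norm} and Proposition \ref{prop:dirichlet},
\begin{equation}\label{eq:gamma-energy}
2\gamma(\mu)=\En(\mu).
\end{equation}
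This leads to an explicit bound for products of matrices with different laws.

\begin{proposition}\label{prop:nonstationary}
Let $g_1,\ldots,g_n$ be independent elements of $\SL_2(\C)$ whose laws $\mu_1,\ldots,\mu_n$ have finite first moments. Then
$$\E\log\|g_n\cdots g_1\|\geq\frac12\sum_{k=1}^n\gamma(\check\mu_k*\mu_k).$$
\end{proposition}

\begin{proof}
We have $\log\|g\|\geq\frac12\psi(g)$ by \eqref{eq:psi-norm}. Apply Proposition \ref{prop:martingale} with the indices in reverse order, and then \eqref{eq:gamma-energy} to the symmetric measures $\check\mu_k*\mu_k$.
\end{proof}

\begin{remark}\rm
Exponential growth of non-stationary products was proved, under non-degeneracy assumptions, by Goldsheid \cite{goldsheid} and by Gorodetski and Kleptsyn \cite{GK}. The constant $\frac12$ above cannot be improved. Indeed, if the laws are alternately $\mu$ and $\check\mu$, then both sides are equal to $\frac n2\gamma(\check\mu*\mu)+o(n)$.
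\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lyapunov}]
Since $\mu$ is symmetric, we can replace $g$ by $g^{-1}$ in the definition of $\En(\mu)$. The integral in that definition is continuous on $\Hil$, and smooth functions are dense. So \eqref{eq:lyapunov} is a restatement of \eqref{eq:gamma-energy}. It expresses $\gamma$ as an infimum of linear functions of $\mu$, which gives the first inequality in \eqref{eq:lyap-ineq}.

For the second one, apply Proposition \ref{prop:nonstationary} to $2n$ matrices whose laws are alternately $\mu$ and $\eta$. We have $\gamma(\check\mu*\mu)=\gamma(\mu*\mu)=2\gamma(\mu)$, and similarly for $\eta$. Dividing by $n$ and letting $n\to\infty$ gives $\gamma(\eta*\mu)\geq\gamma(\mu)+\gamma(\eta)$.

Lemma \ref{lemma:counterexample} below shows that both inequalities fail on $\SL_3(\R)$. The block diagonal embedding of $\SL_3(\R)$ in $\SL_m(\R)$ preserves the operator norm, so they fail for every $m\geq3$.
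\end{proof}

\appendix

\section{Two auxiliary computations}

We collect here the explicit calculations needed in Section \ref{sec:lyapunov}.

\begin{lemma}\label{lemma:energy}
Let $g\in\SL_2(\C)$ and $t:=2\log\|g\|=2\log\|g^{-1}\|$. Then $D(\theta_g)=t\coth t-1$, where the right-hand side is read as $0$ for $t=0$. In particular, $t-1\leq D(\theta_g)\leq t$.
\end{lemma}

\begin{proof}
For $k,k'\in\SU(2)$ we have $\theta_{kgk'}=\theta_g\circ k'$. So we may assume that $g={\rm diag}(e^{t/2},e^{-t/2})$ with $t>0$. Set $\beta:=e^{2t}$ and $u:=|z|^2$. Up to an additive constant, $\theta_g$ equals $\frac12\log\frac{\beta u+1}{u+1}$. In polar coordinates we find
$$D(\theta_g)=\frac12\int_0^\infty\frac{(\beta-1)^2u}{(\beta u+1)^2(u+1)^2}\,\diff u.$$
The integrand is equal to
$$\frac{\beta+1}{\beta-1}\Big(\frac\beta{\beta u+1}-\frac1{u+1}\Big)-\frac\beta{(\beta u+1)^2}-\frac1{(u+1)^2}.$$
Hence $D(\theta_g)=\frac12\big(\frac{\beta+1}{\beta-1}\log\beta-2\big)=t\coth t-1$. The last assertion follows because $t\coth t-t=2t/(e^{2t}-1)$ lies in $[0,1]$.
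\end{proof}

\begin{lemma}\label{lemma:counterexample}
There are compactly supported symmetric probability measures $\mu$ and $\eta$ on $\SL_3(\R)$ such that $\gamma(\mu)=0$, $\gamma(\eta*\mu)<\gamma(\eta)$ and $\gamma((1-\varepsilon)\mu+\varepsilon\eta)<\varepsilon\gamma(\eta)$ for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $\mu$ be the Haar measure of $\SO(3)$, so that $\gamma(\mu)=0$. For $t>0$, set $a:={\rm diag}(e^t,e^{-t},1)$. Let $\eta$ be the law of $kak'$, where $k$ and $k'$ are independent uniform rotations of the plane of the first two coordinates. This measure is symmetric, because $a^{-1}$ is conjugate to $a$ by such a rotation. At each step the direction of a vector of that plane is made uniform, so
$$\gamma(\eta)=\frac1{4\pi}\int_0^{2\pi}\log\big(e^{2t}\cos^2\alpha+e^{-2t}\sin^2\alpha\big)\,\diff\alpha=\log\cosh t.$$

Let $x$ be a uniform unit vector of $\R^3$, independent of all the matrices, and set $c:=\E\log\|ax\|$. The first coordinate $x_1$ is uniform on $[-1,1]$, so $\E\log|x_1|=-1$. As $t\to\infty$, we get $c-t\to-1$ and $\gamma(\eta)-t\to-\log2$. We can therefore fix $t$ such that $c<\gamma(\eta)$.

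For any fixed matrix $M$ we have $\log\|M\|-1\leq\E\log\|Mx\|\leq\log\|M\|$. Hence Lyapunov exponents can be computed from $\E\log\|g_n\cdots g_1x\|$. Write this quantity as the sum of the expected increments of the logarithm of the norm.

For the law $\eta*\mu$, each step begins with a uniform rotation, so each expected increment is $c$. Thus $\gamma(\eta*\mu)=c<\gamma(\eta)$. For the law $(1-\varepsilon)\mu+\varepsilon\eta$, a step drawn from $\mu$ contributes $0$. A step drawn from $\eta$ contributes $c$ on average if the previous step was drawn from $\mu$, and at most $t$ in any case. It follows that
$$\gamma\big((1-\varepsilon)\mu+\varepsilon\eta\big)\leq\varepsilon\big((1-\varepsilon)c+\varepsilon t\big).$$
This is less than $\varepsilon\gamma(\eta)$ when $\varepsilon$ is small.
\end{proof}

\end{document}
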